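\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Av}{\mathrm{Av}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Sl}{\mathrm{Sl}}
\newcommand{\ot}{\mathbin{\bar\otimes}}
\newcommand{\cotens}{\mathbin{\square}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
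\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Factor theorems for stationary $W^*$-dynamics]{Non-commutative factor theorems for stationary $W^*$-dynamics of product groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G=G_1\times G_2$, and let $G_i$ act ergodically on a von Neumann algebra $\cM_i$, of any type, with a faithful normal stationary state. We classify the $G$-invariant von Neumann subalgebras of $\cM_1\ot\cM_2$. Each is, in a unique way, a cotensor product $\cP_1\cotens_\K\cP_2$ of invariant subalgebras over a compact quantum group $\K$. It splits exactly when $\K$ is trivial, and every second countable compact quantum group occurs.

We obtain an Intermediate Factor Theorem, and factor theorems for irreducible lattices and their crossed products, in which the Poisson boundary is replaced by an arbitrary product of ergodic stationary systems. We also determine all intermediate subfactors of a tensor product of two irreducible inclusions of $\mathrm{II}_1$ factors.
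\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A factor theorem asserts that an action has no quotients besides the visible ones. The model is Margulis' description of the measurable quotients of $G/P$ under a higher rank lattice \cite{Ma91}, together with its relative form, the intermediate factor theorem (see \cite{NZ02}). Bader and Shalom \cite{BS06} proved both statements for the Poisson boundary $B=B_1\times B_2$ of an arbitrary product group $G=G_1\times G_2$.

In operator algebras, the basic splitting theorem is that of Ge and Kadison \cite{GK96}. Boutonnet and Houdayer \cite{BH23} proved a factor theorem for $L(\Gamma)\subset L^\infty(B)\rtimes\Gamma$, where $\Gamma<G$ is a lattice with dense projections. Amrutam, Jiang and Zhou \cite{AJZ25} showed that invariant subalgebras between $\cN$ and $\cN\ot L^\infty(B)$ split when $\cN$ is tracial and each $G_i$ acts ergodically on it, preserving the trace. They also began a study of the obstructions to splitting. Later developments include \cite{AJZ26,HL26,Zh26}.

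These dynamical results all depend on the contraction properties of a boundary, and for other actions splitting can fail. Indeed, if a compact group $K$ acts on $Y_1$ and $Y_2$, commuting with $G_1$ and $G_2$, then $(Y_1\times Y_2)/K$ is a $G$-factor of $Y_1\times Y_2$. We prove that nothing else can happen, for any ergodic stationary actions on any von Neumann algebras, once compact groups are replaced by compact quantum groups.

Throughout, $G_i$ is a locally compact second countable (lcsc) group with an admissible probability measure $\mu_i$, and $\cM_i$ is an \emph{ergodic $G_i$-von Neumann algebra with a faithful normal $\mu_i$-stationary state $\varphi_i$}. We let $G=G_1\times G_2$ act on
\[
\cM=\cM_1\ot\cM_2 .
\]
Poisson boundaries are examples, and so are all ergodic actions preserving a faithful normal state.

\begin{definition}
A \textbf{Goursat datum} consists of $G_i$-invariant von Neumann subalgebras $\cP_i\subset\cM_i$, a compact quantum group $\K$, and actions
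\[
\alpha:\cP_1\to\cP_1\ot L^\infty(\K),\qquad \beta:\cP_2\to L^\infty(\K)\ot\cP_2
\]
which commute with $G_1$ and $G_2$ respectively, and in each of which every irreducible representation of $\K$ occurs. Its \textbf{cotensor product} is
\[
\cP_1\cotens_\K\cP_2=\{x\in\cP_1\ot\cP_2:(\alpha\otimes\id)(x)=(\id\otimes\beta)(x)\}.
\]
Two data are isomorphic if they have the same $\cP_i$ and their actions differ by a single isomorphism of quantum groups.
\end{definition}

Our first main result is the following.

\begin{thm}[Factor Theorem]\label{thm:factor}
The cotensor product is a bijection from isomorphism classes of Goursat data onto the $G$-invariant von Neumann subalgebras of $\cM_1\ot\cM_2$.
\end{thm}

The subalgebra is not assumed to contain a tensor leg, or to be the range of a conditional expectation. For compact groups acting on themselves, the theorem is Goursat's lemma on subgroups of a direct product. Its relative form removes the boundary hypothesis from the theorems of \cite{BS06,AJZ25}.

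\begin{thm}[Intermediate Factor Theorem]\label{thm:ift}
Let $\cN$ be a $G$-von Neumann algebra. Suppose that its center has a faithful normal $G$-invariant state for which $G_1$ and $G_2$ are both weakly mixing. Then every $G$-invariant von Neumann algebra $\cN\subset\cD\subset\cN\ot\cM_1\ot\cM_2$ has the form
\[
\cD=\cN\ot(\cP_1\cotens_\K\cP_2)
\]
for a Goursat datum.
\end{thm}

Weak mixing is the same as ergodicity if $G_i$ has no non-trivial finite dimensional unitary representation. In general it cannot be weakened to ergodicity (Example~\ref{ex:sharp}), although it can for boundaries (Remark~\ref{rem:boundary}).

We next extend the factor theorems of Bader--Shalom and Boutonnet--Houdayer for lattices.

\begin{thm}\label{thm:lattice}
Let $\Gamma<G$ be a lattice such that each $G_i$ is weakly mixing on $G/\Gamma$.
\begin{enumerate}
\item Every $\Gamma$-invariant von Neumann subalgebra of $\cM$ is $G$-invariant, and hence is a cotensor product.
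\item Suppose also that for $i=1,2$ and every $e\neq(\gamma_1,\gamma_2)\in\Gamma$, the space $G_i/C_{G_i}(\gamma_i)$ has no invariant probability measure. Then the von Neumann algebras between $L(\Gamma)$ and $\cM\rtimes\Gamma$ are exactly the algebras $(\cP_1\cotens_\K\cP_2)\rtimes\Gamma$.
\end{enumerate}
All these hypotheses hold if the $G_i$ are non-trivial connected semisimple Lie groups with trivial center and no compact factors, and $\Gamma$ has dense projections.
\end{thm}

For instance, let $\Gamma$ be an irreducible lattice in $PSL_2(\mathbb R)\times PSL_2(\mathbb R)$, and let $X_1,X_2$ be any two ergodic probability measure preserving $PSL_2(\mathbb R)$-spaces. Then every $\Gamma$-factor of $X_1\times X_2$ is of the form $(Y_1\times Y_2)/K$, with $Y_i$ a factor of $X_i$ and $K$ a compact group. For homogeneous $X_i$, statements of this kind come from Ratner's theorems (see \cite{Wi94}). To our knowledge, the general statement is new even in this commutative case.

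The obstruction to splitting can now be described exactly.

\begin{thm}\label{thm:obstruction}
Let $\cQ=\cP_1\cotens_\K\cP_2$ come from a Goursat datum.
\begin{enumerate}
\item We have $\cQ\cap\cM_i=\cP_i^\K$. The algebra $\cQ$ splits if and only if $\K$ is trivial.
\item If one of the $(\cM_i,\varphi_i)$ is a $(G_i,\mu_i)$-boundary, then $\K$ is trivial. If one of the $\cM_i$ is abelian, then $\K$ is a compact group. If one of the $\varphi_i$ is a trace, then $\K$ is of Kac type.
\item Every second countable compact quantum group occurs, already for state preserving actions of $G_1=G_2=\mathbb Z$.
\end{enumerate}
\end{thm}

Inner actions give two applications. The first is a two-sided version of the Ge--Kadison theorem.

\begin{cor}\label{cor:subfactor}
Let $\cN_i\subset\cM_i$ be irreducible inclusions of $\mathrm{II}_1$ factors, of finite or infinite index. The von Neumann algebras between $\cN_1\ot\cN_2$ and $\cM_1\ot\cM_2$ are exactly the algebras $\cP_1\cotens_\K\cP_2$, where
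\[
\cN_i\subset\cP_i^\K\subset\cP_i\subset\cM_i
\]
and $\K$ is a compact quantum group of Kac type, all of whose irreducible representations occur in both $\cP_i$. These data are unique up to isomorphism.
\end{cor}

Intermediate subfactors of finite index tensor products were considered in \cite{Wa96,GX11}. The recent solution of Popa's problem on maximal injective subalgebras \cite{TP26} concerns inclusions of the same shape, but only their injective intermediate algebras.

For the second application, recall from \cite{AJ23} that a countable group $\Gamma$ has the ISR property if every von Neumann subalgebra of $L(\Gamma)$ normalized by $\Gamma$ equals $L(\Lambda)$ for some $\Lambda\lhd\Gamma$. Products of certain negatively curved groups were treated in \cite{AJ23,CDS23}.

\begin{cor}\label{cor:isr}
The direct product of two ICC groups with the ISR property has the ISR property.
\end{cor}

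All these results rest on one observation: averaging over $G_1$ and $G_2$ in an interlaced way shows that an invariant subalgebra is closed under an additional, ternary, product. The average is a non-commutative relative of the cubic averages for commuting transformations \cite{Ho09}. Averaging over one group at a time is standard, see \cite{BBHP22}. The appearance of a compact group is reminiscent of Veech's theorem \cite{Ve82}, and we reconstruct $\K$ in the spirit of Woronowicz's Tannaka--Krein duality \cite{Wo88}. Cotensor products are familiar from Hopf algebra theory and are close to the Longo--Rehren construction \cite{LR95}. A Goursat lemma for commutative algebras in braided fusion categories is proved in \cite{DNO13}.

\subsection*{Organization of this paper}
Section~\ref{sec:prelim} fixes notation and introduces the ternary product. In Section~\ref{sec:main} we prove Theorem~\ref{thm:master}, which contains Theorem~\ref{thm:factor}. Theorems~\ref{thm:ift} and~\ref{thm:lattice} are derived from it in Section~\ref{sec:ift}. Section~\ref{sec:obstruction} treats the obstructions, and Section~\ref{sec:inner} the two corollaries.

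\section{Preliminaries}\label{sec:prelim}

\subsection*{Conventions}
Von Neumann algebras have separable preduals, subalgebras are unital, and group actions are continuous and denoted by $\sigma$. The words ``weak'' and ``normal'' refer to the $\sigma$-weak topology. We write $\odot$ for the algebraic tensor product and $\|x\|_\varphi=\varphi(x^*x)^{1/2}$. Inner products are linear in the first variable, $\omega_{\eta,\xi}=\langle\,\cdot\,\eta,\xi\rangle$, and $\theta_{\eta,\xi}=\langle\,\cdot\,,\xi\rangle\eta$. We freely use Tomiyama's slice map theorem: an element of $\cM_1\ot\cM_2$ whose slices lie in von Neumann subalgebras $\cP_1$ and $\cP_2$ belongs to $\cP_1\ot\cP_2$.

\subsection{Stationary states and averages}
A probability measure $\mu$ on an lcsc group $H$ is admissible if it is absolutely continuous and its support generates $H$ as a semigroup. A state $\varphi$ is $\mu$-stationary if $\varphi\circ T=\varphi$, where $T(x)=\int\sigma_g^{-1}(x)\,d\mu(g)$. Let $\nu_n$ be the image of $\frac1n\sum_{k=1}^n\mu^{*k}$ under inversion. To \emph{average over $H$} will mean to integrate against $\nu_n$ and let $n\to\infty$. The next lemma is well known, compare \cite[Proposition~2.7]{BBHP22}.

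\begin{lemma}\label{lem:average}
Let $\varphi$ be a faithful normal $\mu$-stationary state on an $H$-von Neumann algebra $\cL$. For $x\in\cL$, the elements $\int\sigma_g(x)\,d\nu_n(g)$ converge strongly to an element $\Av(x)\in\cL^H$. We have $\varphi\circ\Av=\varphi$ and $\|\Av(x)\|_\varphi\le\|x\|_\varphi$. If the action is ergodic, then $\Av(x)=\varphi(x)1$.
\end{lemma}

\begin{proof}
By the Schwarz inequality, $T$ is a $\|\cdot\|_\varphi$-contraction. By the mean ergodic theorem, the averages, which are bounded in norm, converge strongly to an element $y$ with $T(y)=y$. Then
\[
\int\|\sigma_g^{-1}(y)-y\|_\varphi^2\,d\mu(g)=\varphi(T(y^*y))-\varphi(y^*y)=0,
\]
so $y$ is invariant. The other assertions follow.
\end{proof}

An action preserving a faithful normal state $\psi$ on $\cN$ is \textbf{weakly mixing} if $L^2(\cN,\psi)\ominus\C1$ has no non-zero finite dimensional invariant subspace. The tensor product of this representation with its conjugate then has no invariant vector, and the mean ergodic theorem gives
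\begin{equation}\label{eq:wm}
\int|\psi(a\sigma_g(b))-\psi(a)\psi(b)|\,d\nu_n(g)\to0\qquad(a,b\in\cN).
\end{equation}

The following standard fact will take the place of conditional expectations.

\begin{lemma}\label{lem:graph}
Let $\cQ\subset\cL$ be von Neumann algebras and $\varphi$ a faithful normal state on $\cL$. If $x\in\cL$ and $x_n\in\cQ$ satisfy $\|x_n-x\|_\varphi+\|x_n^*-x^*\|_\varphi\to0$, then $x\in\cQ$.
\end{lemma}

\begin{proof}
We may assume that all these elements are self-adjoint. In the GNS representation, $x_n\zeta\to x\zeta$ for $\zeta$ in the dense subspace $\cL'\Omega$. Since
\[
\big((x_n+i)^{-1}-(x+i)^{-1}\big)(x+i)\zeta=(x_n+i)^{-1}(x-x_n)\zeta,
\]
the resolvents converge strongly. Hence $(x+i)^{-1}\in\cQ$.
\end{proof}

\subsection{Compact quantum groups}\label{sec:cqg}
We refer to \cite{DK94,NT13}. A unitary representation of a Hopf $*$-algebra is a unitary matrix $u$ over it with $\Delta(u_{ij})=\sum_ku_{ik}\otimes u_{kj}$. A Hopf $*$-algebra spanned by the entries of its unitary representations is the algebra $\cO(\K)$ of a compact quantum group $\K$. It is weakly dense in $L^\infty(\K)$, on which the Haar state $h$ is faithful and normal.

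The entries $u^\pi_{ij}$ of a complete family of inequivalent irreducible unitary representations form a basis of $\cO(\K)$, and $h(u^\pi_{ij})=0$ for non-trivial $\pi$. By the orthogonality relations, the dual functionals $\omega^\pi_{ij}$ are normal and separate the points of $L^\infty(\K)$. The matrix $\bar u^\pi=((u^\pi_{ij})^*)$ is similar to an irreducible unitary representation $u^{\bar\pi}$. If every $\bar u^\pi$ is unitary, $\K$ is of Kac type.

A right action is a normal unital embedding $\alpha:\cP_1\to\cP_1\ot L^\infty(\K)$ with $(\alpha\otimes\id)\alpha=(\id\otimes\Delta)\alpha$. Left actions $\beta$ are defined symmetrically. Tuples $a$ and $b$ satisfying
\begin{equation}\label{eq:multiplet}
\alpha(a_j)=\sum_ia_i\otimes u_{ij},\qquad\beta(b_i)=\sum_ju_{ij}\otimes b_j
\end{equation}
are called \textbf{$u$-multiplets}. An irreducible representation \textbf{occurs} in an action if it has a non-zero multiplet. The entries of the multiplets of irreducible representations span a weakly dense subspace.

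\subsection{A ternary product}
For $x,y,z\in\cM$, define
\[
[x,y,z]=(\id\otimes\varphi_2\otimes\varphi_1\otimes\id)(x_{12}\,y_{32}\,z_{34})\in\cM,
\]
with leg notation in $\cM_1\ot\cM_2\ot\cM_1\ot\cM_2$. This is normal in each variable, and on elementary tensors
\begin{equation}\label{eq:ternary}
[x_1\otimes x_2,\,y_1\otimes y_2,\,z_1\otimes z_2]=\varphi_2(x_2y_2)\,\varphi_1(y_1z_1)\,x_1\otimes z_2 .
\end{equation}

Let $(H_i,\Omega_i)$ be the GNS space of $\varphi_i$, and let $\Omega=\Omega_1\otimes\Omega_2$. For $x\in\cM$, $\xi\in H_1$ and $\eta\in H_2$, consider the slices
\[
s_x(\eta)=(\id\otimes\omega_{\eta,\Omega_2})(x)\in\cM_1,\qquad t_x(\xi)=(\omega_{\Omega_1,\xi}\otimes\id)(x)\in\cM_2 .
\]
They depend norm continuously on $\eta$ and $\xi$. The functionals used here are norm dense in the preduals, because they separate points. Define $\Psi_x\in B(H_2,H_1)$ by
\[
\langle\Psi_x\eta,\xi\rangle=\langle x(\Omega_1\otimes\eta),\xi\otimes\Omega_2\rangle .
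\]
Then
\begin{equation}\label{eq:psi}
\Psi_x\eta=s_x(\eta)\Omega_1,\qquad\Psi_x^*\xi=t_x(\xi)^*\Omega_2,\qquad\Psi_{a\otimes b}=\theta_{a\Omega_1,b^*\Omega_2}.
\end{equation}
In particular, the normal map $x\mapsto\Psi_x$ is injective.

If the states are traces, $\Psi_x$ is Hilbert--Schmidt. In general it need not be compact, and part (2) below is our substitute.

\begin{lemma}\label{lem:ternary}
Let $x,y,z\in\cM$.
\begin{enumerate}
\item There is a normal linear map $B(H_1,H_2)\to\cM$, $R\mapsto x\circ_Rz$, with $\Psi_{x\circ_Rz}=\Psi_xR\Psi_z$. Its value at $R=\Psi_y^*$ is $[x,y^*,z]$, and its value at $R=\theta_{\eta,\xi}$ is $s_x(\eta)\otimes t_z(\xi)$.
\item Let $w=[x,x^*,x]^*$. Then $\Psi_w$ is compact, and its range has the same closure as the range of $\Psi_{x^*}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $J_i:H_1\otimes H_2\to H_1\otimes H_i\otimes H_2$ insert $\Omega_i$ in the middle, and put
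\[
x\circ_Rz=J_2^*(x\otimes1)(1\otimes R\otimes1)(1\otimes z)J_1 .
\]
This is normal in each of $x,R,z$. For elementary $x$ and $z$ it equals $\langle x_2Rz_1\Omega_1,\Omega_2\rangle\,x_1\otimes z_2$. All the assertions now follow for elementary tensors from \eqref{eq:ternary} and \eqref{eq:psi}, and in general by normality.

(2) Consider the conjugate linear operators $X\eta=s_x(\eta)^*\Omega_1$ and $Z\xi=t_z(\xi)\Omega_2$. They are Hilbert--Schmidt, since
\[
\langle X\eta,\xi\rangle=\langle x^*\Omega,\xi\otimes\eta\rangle,\qquad\langle Z\xi,\eta\rangle=\langle z\Omega,\xi\otimes\eta\rangle .
\]
We claim that $\Psi_{(x\circ_Rz)^*}=XRZ^*$. For $R=\theta_{\eta,\xi}$ both sides equal $\theta_{X\eta,Z\xi}$, and both sides are conjugate linear and normal in $R$. This proves the claim, so $\Psi_w$ is compact.

Let $\Sl(x)$ be the norm closure of $s_x(H_2)$. It is also the closure of the set of all slices of $x$ in $\cM_1$, so $\Sl(x^*)=\Sl(x)^*$. By \eqref{eq:psi} and (1), the map $s_x$ vanishes on $\ker\Psi_x$, and $s_{w^*}=s_x\circ\Psi_x^*\Psi_x$. The range of $\Psi_x^*\Psi_x$ is dense in $(\ker\Psi_x)^\perp$, whence $\Sl(w^*)=\Sl(x)$. Taking adjoints gives $\Sl(w)=\Sl(x^*)$. Now apply both sides to $\Omega_1$.
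\end{proof}

\section{Classification of invariant subalgebras}\label{sec:main}

We work inside a larger algebra, so as to treat tensor products and crossed products together.

\begin{definition}\label{def:enlargement}
A \textbf{weakly mixing enlargement} of $\cM$ is a $G$-von Neumann algebra $\cL\supset\cM$, with a faithful normal $G$-equivariant conditional expectation $\E:\cL\to\cM$ and a $G$-invariant von Neumann subalgebra $\cN\subset\cL$, such that:
\begin{enumerate}
\item $\E(\cN)=\C1$, and the span of $\cN\cM$ is weakly dense in $\cL$;
\item each $G_i$ is weakly mixing on $\cN$ for the invariant state $\psi=\E|_\cN$.
\end{enumerate}
The algebras $\cN$ and $\cM$ need not commute.
\end{definition}

\begin{thm}\label{thm:master}
Let $\cL$ be a weakly mixing enlargement of $\cM$, and let $\cD\subset\cL$ be a $G$-invariant von Neumann subalgebra. Then there is a Goursat datum, unique up to isomorphism, such that
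\[
\E(\cD)=\cD\cap\cM=\cP_1\cotens_\K\cP_2 .
\]
\end{thm}

The cotensor product of a Goursat datum is clearly a $G$-invariant von Neumann algebra, so the case $\cL=\cM$, $\cN=\C1$ is Theorem~\ref{thm:factor}.

For the rest of the section, put
\[
\cQ=\cD\cap\cM,\qquad V=\E(\cD),\qquad\cQ_0=\cQ\cap(\cM_1\odot\cM_2).
\]
Thus $V$ is a self-adjoint subspace of $\cM$ containing $\cQ$.

Here is the plan. We first show that the ternary product maps $V$ into $\cQ$. The operators $\Psi_x$, $x\in V$, then decompose into blocks of finite multiplicity. These blocks will be the irreducible representations of $\K$, and the multiplicities their dimensions. Ergodicity lets us transport the product of $\cQ$ to their matrix coefficients. Finally we pass from algebraic tensors to weak closures.

\subsection{Stability under the ternary product}

\begin{lemma}\label{lem:stable}
We have $[V,V,V]\subset\cQ$.
\end{lemma}

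\begin{proof}
The state $\varphi=(\varphi_1\otimes\varphi_2)\circ\E$ on $\cL$ is faithful, normal, and $\mu_i$-stationary for $i=1,2$. Let $\Av_i$ be the average over $G_i$, and consider the conditional expectations
\[
F_1=(\id\otimes\varphi_2)\circ\E:\cL\to\cM_1,\qquad F_2=(\varphi_1\otimes\id)\circ\E:\cL\to\cM_2 .
\]
We claim that $\Av_1=F_2$. By ergodicity, the two maps agree on $\cM_1\odot\cM_2$. Let $a,b\in\cN$ with $\psi(b)=0$, and let $m,m'\in\cM$. Then
\[
\varphi(m'a\,\sigma_g(bm))=\psi(a\sigma_g(b))\,\varphi(m'\sigma_g(m)),
\]
which averages to $0$ by \eqref{eq:wm}. So $\Av_1(bm)=0=F_2(bm)$. Both maps are $\|\cdot\|_\varphi$-contractions, and the claim follows. In the same way $\Av_2=F_1$. In particular $F_1(\cD)\subset\cD$.

For $x,y,z\in\cL$, put
\[
\Theta_n(x,y,z)=\int_{G_1}F_1(x\sigma_g(y))\,\sigma_g(z)\,d\nu_n(g).
\]
This belongs to $\cD$ if $x,y,z$ do. It therefore suffices to prove that
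\begin{equation}\label{eq:limit}
\Theta_n(x,y,z)\to[\E(x),\E(y),\E(z)]\quad\text{weakly.}
\end{equation}

First let $x=(x_1\otimes x_2)a$ and $y=b(y_1\otimes y_2)$, with $a,b\in\cN$. The integrand is then
\[
\psi(a\sigma_g(b))\,\varphi_2(x_2y_2)\,x_1\sigma_g(y_1z).
\]
By \eqref{eq:wm} and the claim, its average is $\psi(a)\psi(b)\varphi_2(x_2y_2)\,x_1F_2(y_1z)$, which is the right side of \eqref{eq:limit}.

Since $F_1$ is $G_1$-equivariant, the Schwarz inequality and stationarity give, for all $x,y,z$ and $n$,
\begin{align*}
\|\Theta_n(x,y,z)\|_\varphi^2&\le\|x\|^2\,\varphi(z^*F_1(y^*y)z),\\
\|\Theta_n(x,y,z)^*\|_\varphi&\le\|y\|\,\|z\|\,\|x^*\|_\varphi .
\end{align*}
In the GNS representation of $\varphi$, let $c\in\cL'$ and $f=\langle\,\cdot\,\Omega_\varphi,c\,\Omega_\varphi\rangle$. Then $|f(v)|\le\|c\|\min(\|v\|_\varphi,\|v^*\|_\varphi)$. So the forms $f(\Theta_n(x,y,z))$ are equicontinuous for the $\sigma$-strong$^*$ topology, separately in $x$ and in $y$. The special elements $x$ and $y$ above span dense subspaces for this topology. Extending one variable at a time, we obtain \eqref{eq:limit} after applying $f$. These normal functionals separate points and the sequence is bounded, so \eqref{eq:limit} follows.
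\end{proof}

\subsection{Decomposition into multiplets}
Let $\cW\subset B(H_2,H_1)$ be the weak closure of $\{\Psi_x:x\in V\}$. By Lemmas~\ref{lem:ternary}(1) and~\ref{lem:stable}, we have $\cW\cW^*\cW\subset\cW$ and
\begin{equation}\label{eq:circ}
x\circ_Rz\in\cQ\qquad(x,z\in V,\ R\in\cW^*).
\end{equation}

The finite rank operators in $\cW$ are weakly dense in $\cW$. Indeed, let $x\in V$ and $w=[x,x^*,x]^*\in\cQ$. By Lemma~\ref{lem:ternary}(2), the spectral projections $p_n=1_{[1/n,\infty)}(\Psi_w\Psi_w^*)$ have finite rank, and $p_n\Psi_{x^*}\to\Psi_{x^*}$ strongly. Each $p_n$ is a norm limit of polynomials in $\Psi_w\Psi_w^*$, so $p_n\Psi_{x^*}\in\cW$.

Consider the weakly closed $*$-algebra generated by $\cW$ on $H_1\oplus H_2$. Its upper right corner is $\cW$. It is generated by finite rank operators, so on its support it is a product of type I factors, each acting with finite multiplicity. We thus obtain a countable set $I$, integers $d_\pi\geq1$, and non-zero Hilbert spaces $H_{i,\pi}$ such that
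\begin{equation}\label{eq:blocks}
H_i':=\bigoplus_{\pi\in I}H_{i,\pi}\otimes\C^{d_\pi}\subset H_i,\qquad\cW=\prod_{\pi\in I}B(H_{2,\pi},H_{1,\pi})\otimes1_{d_\pi}.
\end{equation}
The operators in $\cW$ vanish on the orthogonal complement of $H_2'$. Since $\theta_{\Omega_1,\Omega_2}=\Psi_1\in\cW$, there is an index $\mathbf 1\in I$ with $d_{\mathbf 1}=1$ and $\Omega_i\in H_{i,\mathbf 1}$.

Let $(e_j)$ be the standard basis of $\C^{d_\pi}$. Define spaces of $d_\pi$-tuples
\begin{align*}
\cA_\pi&=\operatorname{span}\{(s_x(\eta\otimes e_j))_j:x\in V,\ \eta\in H_{2,\pi}\},\\
\cB_\pi&=\operatorname{span}\{(t_x(\xi\otimes e_j))_j:x\in V,\ \xi\in H_{1,\pi}\}.
\end{align*}
Let $\cP_1^0\subset\cM_1$ and $\cP_2^0\subset\cM_2$ be the spans of the entries of all the $\cA_\pi$ and all the $\cB_\pi$. For tuples of equal length, write $a\cdot b=\sum_ja_j\otimes b_j$.

By \eqref{eq:psi} and \eqref{eq:blocks}, each $a\in\cA_\pi$ and $b\in\cB_\pi$ satisfy
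\begin{equation}\label{eq:orth}
a_j\Omega_1=\xi_a\otimes e_j,\qquad b_j^*\Omega_2=\eta_b\otimes e_j,
\end{equation}
where $\xi_a$ and $\eta_b$ range over dense subspaces of $H_{1,\pi}$ and $H_{2,\pi}$. Since the $\Omega_i$ are separating, taking entries gives linear isomorphisms
\begin{equation}\label{eq:direct}
\bigoplus_\pi\cA_\pi\odot\C^{d_\pi}\cong\cP_1^0,\qquad\bigoplus_\pi\cB_\pi\odot\C^{d_\pi}\cong\cP_2^0 .
\end{equation}

\begin{lemma}\label{lem:algebraic}
Every slice of an element of $V$ lies in the norm closure of the corresponding $\cP_i^0$. Moreover,
\[
\cQ_0=\operatorname{span}\{a\cdot b:\pi\in I,\ a\in\cA_\pi,\ b\in\cB_\pi\}.
\]
\end{lemma}

\begin{proof}
For $x\in V$, the maps $s_x$ and $t_x$ are norm continuous and vanish on the orthogonal complements of $H_2'$ and $H_1'$. This gives the first assertion.

For $R=\theta_{\eta,\xi}\otimes1_{d_\pi}\in\cW^*$, we have $x\circ_Rz=\sum_js_x(\eta\otimes e_j)\otimes t_z(\xi\otimes e_j)$. So $a\cdot b\in\cQ_0$ by \eqref{eq:circ}. Conversely, if $x\in\cQ_0$, then $\Psi_x$ has finite rank. Its generalized inverse $R$ is a finite sum of operators of the above form, and $\Psi_xR\Psi_x=\Psi_x$. Hence $x=x\circ_Rx$ lies in the span.
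\end{proof}

\subsection{The quantum group}
Let $C$ be the coalgebra with basis $\{u^\pi_{ij}:\pi\in I,\ 1\le i,j\le d_\pi\}$ and
\[
\Delta(u^\pi_{ij})=\sum_ku^\pi_{ik}\otimes u^\pi_{kj},\qquad\varepsilon(u^\pi_{ij})=\delta_{ij}.
\]
By \eqref{eq:direct}, we can define coactions $\alpha:\cP_1^0\to\cP_1^0\odot C$ and $\beta:\cP_2^0\to C\odot\cP_2^0$ by imposing \eqref{eq:multiplet}, with $u=u^\pi$, on $\cA_\pi$ and $\cB_\pi$. Comparing coefficients shows that $\cA_\pi$ and $\cB_\pi$ are then the spaces of all $u^\pi$-multiplets in $\cP_1^0$ and $\cP_2^0$. By Lemma~\ref{lem:algebraic},
\begin{equation}\label{eq:cotensor}
(\alpha\otimes\id)(x)=(\id\otimes\beta)(x)\qquad(x\in\cQ_0).
\end{equation}

Call a set $\cA\subset\cM_i^d$ \textbf{non-degenerate} if no non-zero $c\in\C^d$ satisfies $\sum_jc_ja_j=0$ for all $a\in\cA$. Such a set allows \emph{cancellation}: if $w_1,\dots,w_d$ lie in a vector space and $\sum_ja_j\otimes w_j=0$ for all $a\in\cA$, then every $w_j$ is zero. A \textbf{linked pair} consists of non-degenerate sets $\cA\subset\cM_1^d$ and $\cB\subset\cM_2^d$ such that $a\cdot b\in\cQ$ for all $a\in\cA$ and $b\in\cB$. For example, $(\cA_\pi,\cB_\pi)$ is linked.

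\begin{lemma}\label{lem:linked}
The entries of a linked pair lie in $\cP_1^0$ and $\cP_2^0$. There is a unique $u\in M_d(C)$, called its matrix, such that \eqref{eq:multiplet} holds for all $a\in\cA$ and $b\in\cB$.
\end{lemma}

\begin{proof}
Since $\cB$ is non-degenerate, there are finitely many $b^r\in\cB$ and normal functionals $f^r_j$ on $\cM_2$ with $\sum_rf^r_j(b^r_i)=\delta_{ij}$. Then
\[
a_j=\sum_r(\id\otimes f^r_j)(a\cdot b^r)\in\cP_1^0,
\]
because $a\cdot b^r\in\cQ_0\subset\cP_1^0\odot\cP_2^0$. Symmetrically, $b_j\in\cP_2^0$. By \eqref{eq:cotensor},
\[
\sum_j\alpha(a_j)\otimes b_j=\sum_ia_i\otimes\beta(b_i).
\]
Take $b=b^r$, apply $f^r_j$ to the last leg, and sum over $r$. This gives the first formula in \eqref{eq:multiplet}, with $u_{ij}=\sum_r(\id\otimes f^r_j)\beta(b^r_i)$. Substituting it back and cancelling $\cA$ gives the second. Cancellation also gives uniqueness.
\end{proof}

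As $\cQ$ is $G$-invariant, the pair $(\bigcup_{g\in G_1}\sigma_g\cA_\pi,\bigcup_{g\in G_2}\sigma_g\cB_\pi)$ is linked. It contains $(\cA_\pi,\cB_\pi)$, so its matrix is $u^\pi$. Consequently $\cA_\pi$ and $\cB_\pi$ are invariant, and $\alpha$ and $\beta$ are equivariant.

\begin{lemma}\label{lem:product}
If $(\cA,\cB)$ and $(\cA',\cB')$ are invariant linked pairs, then so is the pair formed by all tuples $(a_ia'_k)_{i,k}$ and $(b_ib'_k)_{i,k}$. So is the pair formed by all tuples $(a_i^*)_i$ and $(b_i^*)_i$.
\end{lemma}

\begin{proof}
Since $\cQ$ is a $*$-algebra, only the non-degeneracy of the products needs proof. Suppose that $\sum_{i,k}c_{ik}a_ia'_k=0$ for all $a\in\cA$ and $a'\in\cA'$. Replace $a'$ by $\sigma_g(a')$, multiply on the right by $\sigma_g(m)$ with $m\in\cM_1$, and average over $G_1$. We get
\[
\sum_{i,k}c_{ik}\,\varphi_1(a'_km)\,a_i=0 .
\]
Non-degeneracy of $\cA$ and faithfulness of $\varphi_1$ give $\sum_kc_{ik}a'_k=0$ for all $i$ and $a'$. Hence $c=0$. The argument in $\cM_2$ is the same.
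\end{proof}

\begin{proposition}\label{prop:hopf}
The spaces $\cP_i^0$ are unital $*$-algebras. There is a $*$-algebra structure on $C$ for which $\alpha$ and $\beta$ are unital $*$-homomorphisms and $C=\cO(\K)$, where $\K$ is a compact quantum group with irreducible unitary representations $(u^\pi)_{\pi\in I}$.
\end{proposition}

\begin{proof}
The first assertion follows from Lemmas~\ref{lem:linked} and~\ref{lem:product}. Define $u^\pi_{ij}u^\rho_{kl}$ to be the $((i,k),(j,l))$ entry of the matrix of the product of $(\cA_\pi,\cB_\pi)$ and $(\cA_\rho,\cB_\rho)$. Define $(u^\pi_{ij})^*$ to be the $(i,j)$ entry of the matrix of the adjoint of $(\cA_\pi,\cB_\pi)$. Extend these operations bilinearly and conjugate linearly. By construction, $\alpha$ and $\beta$ preserve products and adjoints, and $\alpha(1)=1\otimes u^{\mathbf 1}$, $\beta(1)=u^{\mathbf 1}\otimes1$.

The axioms of a $*$-bialgebra follow by cancellation. For associativity, expand $\alpha(a_ja'_la''_n)$ with its two bracketings, and cancel the set of triple products, which is non-degenerate by Lemma~\ref{lem:product}. Expanding $\alpha((a_ja'_l)^*)$, $\alpha(a_j^{**})$, $\alpha(1a_j)$ and $\alpha(a_j1)$ shows in the same way that $*$ is an involution and that $u^{\mathbf 1}$ is a unit. The maps $(\id\otimes\Delta)\alpha=(\alpha\otimes\id)\alpha$ and $(\id\otimes\varepsilon)\alpha=\id$ are unital $*$-homomorphisms. By cancellation, so are $\Delta$ and $\varepsilon$.

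By \eqref{eq:orth}, the states $\varphi_i$ vanish on the entries of $\cA_\pi$ and $\cB_\pi$ for $\pi\ne\mathbf 1$. Therefore
\begin{equation}\label{eq:invariant}
(\varphi_1\otimes\id)\alpha=\varphi_1(\cdot)1,\qquad(\id\otimes\varphi_2)\beta=\varphi_2(\cdot)1 .
\end{equation}
Again by \eqref{eq:orth}, we can choose $a\in\cA_\pi$ and $b\in\cB_\pi$ with
\begin{equation}\label{eq:normalized}
\varphi_1(a_j^*a_l)=\delta_{jl}=\varphi_2(b_jb_l^*).
\end{equation}
Applying \eqref{eq:invariant} to $a_j^*a_l$ and to $b_jb_l^*$ gives
\[
\sum_i(u^\pi_{ij})^*u^\pi_{il}=\delta_{jl}1=\sum_iu^\pi_{ji}(u^\pi_{li})^*.
\]
So $u^\pi$ is unitary, and the linear map $u^\pi_{ij}\mapsto(u^\pi_{ji})^*$ is an antipode. By Subsection~\ref{sec:cqg}, $C=\cO(\K)$. Since their entries form a basis, the $u^\pi$ are a complete family of inequivalent irreducible representations.
\end{proof}

\subsection{Weak closures and uniqueness}

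\begin{proof}[Proof of Theorem~\ref{thm:master}]
Let $\cP_i$ be the weak closure of $\cP_i^0$. Then $\overline{\cP_i\Omega_i}=H_i'$, and $V\subset\cP_1\ot\cP_2$ by Lemma~\ref{lem:algebraic}. By \eqref{eq:invariant}, $(\varphi_1\otimes h)\circ\alpha=\varphi_1$. Both states are faithful and normal, so by uniqueness of the GNS representation $\alpha$ extends to a normal embedding $\cP_1\to\cP_1\ot L^\infty(\K)$. The same holds for $\beta$. We have constructed a Goursat datum.

Put
\[
\alpha^\pi_{ij}=(\id\otimes\omega^\pi_{ij})\alpha,\qquad\beta^\pi_{ij}=(\omega^\pi_{ij}\otimes\id)\beta .
\]
These maps are normal and completely bounded. On $u^\pi$-multiplets they act by $a_k\mapsto\delta_{jk}a_i$ and $b_k\mapsto\delta_{ik}b_j$, and they vanish on the multiplets of the other $u^\rho$. Let $e^\pi_{ij}$ denote the matrix units of $1\otimes M_{d_\pi}(\C)$, acting on $H_1'$ or $H_2'$. For $x\in\cP_1\ot\cP_2$,
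\begin{equation}\label{eq:units}
\Psi_{(\alpha^\pi_{ij}\otimes\id)(x)}=e^\pi_{ij}\Psi_x,\qquad\Psi_{(\id\otimes\beta^\pi_{ij})(x)}=\Psi_xe^\pi_{ij}.
\end{equation}
This holds on $\cP_1^0\odot\cP_2^0$ by \eqref{eq:psi} and \eqref{eq:orth}, and hence everywhere by normality. Since the $\omega^\pi_{ij}$ separate points, $x$ belongs to the cotensor product if and only if $\Psi_x$ intertwines all the $e^\pi_{ij}$. By \eqref{eq:blocks}, we conclude that
\[
\cQ\subset V\subset\cP_1\cotens_\K\cP_2 .
\]

Conversely, let $x\in\cP_1\cotens_\K\cP_2$. The normal map
\[
\Pi_\pi=\frac1{d_\pi}\sum_{i,j}\alpha^\pi_{ij}\otimes\beta^\pi_{ji}
\]
sends $a_k\otimes b_l$ to $d_\pi^{-1}\delta_{kl}\,a\cdot b$ when $a\in\cA_\pi$ and $b\in\cB_\pi$, and vanishes on the other summands of $\cP_1^0\odot\cP_2^0$. So it takes values in $\cQ$. By \eqref{eq:units}, $\Pi_\pi(x)=(E_\pi\otimes\id)(x)$, where $E_\pi=\sum_i\alpha^\pi_{ii}$. The map $E_\pi$ induces the orthogonal projection of $H_1'$ onto $H_{1,\pi}\otimes\C^{d_\pi}$, and $E_\pi(a)^*=E_{\bar\pi}(a^*)$.

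For a finite set $F\subset I$, let $p_F$ be the sum of these projections over $F$, and let $x_F=\sum_{\pi\in F}\Pi_\pi(x)\in\cQ$. As $F$ increases to $I$,
\[
x_F\Omega=(p_F\otimes1)x\Omega\to x\Omega,\qquad x_F^*\Omega=(p_{\bar F}\otimes1)x^*\Omega\to x^*\Omega .
\]
Lemma~\ref{lem:graph} gives $x\in\cQ$. Hence $\cQ=V=\cP_1\cotens_\K\cP_2$. Since $x_F$ lies in the weak closure of $\cQ_0$, the same argument shows that $\cQ_0$ is weakly dense in $\cQ$.

It remains to prove uniqueness. Let $(\cP_1',\cP_2',\K',\alpha',\beta')$ be a Goursat datum with cotensor product $\cQ$. The proof of Lemma~\ref{lem:linked} applies to it. It shows that every linked pair has entries in the $\cP_i'$, and satisfies \eqref{eq:multiplet} for $\alpha',\beta'$ and a unique matrix over $L^\infty(\K')$. Applying this to $(\cA_\pi,\cB_\pi)$, we get $\cP_i\subset\cP_i'$ and a linear map $\kappa:C\to L^\infty(\K')$ with
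\[
\alpha'=(\id\otimes\kappa)\alpha\ \text{ on }\cP_1^0,\qquad\beta'=(\kappa\otimes\id)\beta\ \text{ on }\cP_2^0 .
\]
By cancellation, $\kappa$ is a unital $*$-homomorphism respecting $\Delta$.

Suppose that a scalar matrix $t$ satisfies $\kappa(u^\pi)t=t\kappa(u^\rho)$. For $a\in\cA_\pi$ and $b\in\cB_\rho$, the element $x=\sum t_{ij}a_i\otimes b_j$ lies in $\cP_1'\cotens_{\K'}\cP_2'=\cQ$. So $\theta_{\xi_a,\eta_b}\otimes t=\Psi_x\in\cW$. This forces $t=0$ if $\pi\neq\rho$, and $t\in\C1$ if $\pi=\rho$. Thus the $\kappa(u^\pi)$ are inequivalent irreducible representations, and $\kappa$ embeds $C$ in $\cO(\K')$.

Finally, let $v$ be an irreducible representation of $\K'$. The sets of all $v$-multiplets for $\alpha'$ and $\beta'$ are non-degenerate, because in each case the common linear relations form a proper invariant subspace. So they form a linked pair. By Lemma~\ref{lem:linked}, their entries lie in the $\cP_i^0$, and $v=\kappa(u)$ for the matrix $u$ of this pair. Hence $\cP_i'=\cP_i$ and $\kappa(C)=\cO(\K')$.
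\end{proof}

\section{Intermediate factors and lattices}\label{sec:ift}

\begin{proof}[Proof of Theorem~\ref{thm:ift}]
Let $\mathcal Z$ be the center of $\cN$, with its invariant state $\psi$, and put $\cD_0=\cD\cap(\mathcal Z\ot\cM)$. By \cite{SZ99}, every von Neumann algebra between $\cN$ and $\cN\ot\cM$ is generated by $\cN$ and its intersection with $\mathcal Z\ot\cM$. (This is the Ge--Kadison theorem in each fiber of the central decomposition of $\cN$.) So $\cD=\cN\vee\cD_0$.

The algebra $\mathcal Z\ot\cM$, with $\E=\psi\otimes\id$, is a weakly mixing enlargement of $\cM$. By Theorem~\ref{thm:master}, $\cQ=\E(\cD_0)$ is a cotensor product contained in $\cD_0$. For $x\in\cD_0$ and $f\in\mathcal Z$, the slice $(\psi(f\,\cdot)\otimes\id)(x)=\E(fx)$ lies in $\cQ$. The functionals $\psi(f\,\cdot)$ are dense in $\mathcal Z_*$, so $\cD_0=\mathcal Z\ot\cQ$. Hence $\cD=\cN\ot\cQ$.
\end{proof}

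\begin{remark}\label{rem:boundary}
In the setting of \cite[Theorem~1.1]{AJZ25}, where $\cM_i=L^\infty(B_i)$ and $(\cN,\tau)$ is only $G_i$-ergodic, the first step of our argument is enough. Metric ergodicity gives $(\cN\ot\cM)^{G_2}=\cM_1$, as shown there, so again $F_1(\cD)\subset\cD$. Applying this to $\sigma_g(ax)$, for $x\in\cD$, $a\in\cN$ and $g\in G_2$, gives
\[
\big(\tau(a\,\cdot)\otimes\id\otimes(\varphi_2\circ\sigma_g)\big)(x)\in\cD .
\]
The Poisson transform is injective, so the $\varphi_2\circ\sigma_g$ span a dense subspace of the predual. Thus $\cD$ contains all its slices in $\cM_1$, and likewise in $\cM_2$. Therefore it splits.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
We prove both parts together. In (1), let $\cC=\cM$ and $\cC_0=\C1$. In (2), let $\cC=\cM\rtimes\Gamma$ and $\cC_0=L(\Gamma)$, with $\Gamma$ acting by conjugation. Let $E:\cC\to\cM$ be the canonical expectation. The induced algebra
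\[
\cL=\Ind\,\cC=\{f\in L^\infty(G,\cC):f(g\gamma)=\sigma_\gamma^{-1}(f(g))\text{ for }\gamma\in\Gamma\}
\]
carries the action of $G$ by left translation. Embed $\cM$ equivariantly in $\cL$ by $m\mapsto(g\mapsto\sigma_g^{-1}(m))$, and put
\[
\cN=\Ind\,\cC_0,\qquad\E(f)=\int_{G/\Gamma}\sigma_g(E(f(g)))\,d(g\Gamma).
\]
Then $\E$ is a faithful normal equivariant expectation, and $\E(\cN)=\C1$. The products $L^\infty(G/\Gamma)\cM$ span a dense subspace of $\Ind\,\cM$. Trivializing with a Borel section of $G\to G/\Gamma$, we see that $\cN\cM$ spans a dense subspace of $\cL$.

In (1), each $G_i$ is weakly mixing on $\cN=L^\infty(G/\Gamma)$ by hypothesis. In (2),
\[
L^2(\cN)=L^2(G/\Gamma)\oplus\bigoplus_{\gamma}L^2(G/C_\Gamma(\gamma)),
\]
where $\gamma$ runs over representatives of the non-trivial conjugacy classes. Suppose that $L^2(G/C_\Gamma(\gamma))$ had a non-zero finite dimensional $G_i$-invariant subspace, with orthonormal basis $(\xi_k)$. Then $\sum_k|\xi_k|^2$ would be the density of a finite $G_i$-invariant measure. Its image in $G_i/C_{G_i}(\gamma_i)$ would contradict the hypothesis. So in both cases $\cL$ is a weakly mixing enlargement of $\cM$.

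Let $\cD\subset\cC$ be a $\Gamma$-invariant von Neumann subalgebra. By Theorem~\ref{thm:master},
\[
\cQ:=\E(\Ind\,\cD)=(\Ind\,\cD)\cap\cM
\]
is a cotensor product. If $m\in\cQ$, then $\sigma_g^{-1}(m)\in\cD$ for almost every $g$, and so for every $g$ by continuity. Thus $\cQ\subset\cD$.

Let $x\in\cD$, and let $U$ be a small neighborhood of $e$ in $G$. There is $f\in\Ind\,\cD$ which equals $x$ on $U$ and vanishes outside $U\Gamma$. Hence $\cQ$ contains the mean of $\sigma_g(E(x))$ over $U$. Shrinking $U$, we get $E(x)\in\cQ$. Therefore
\[
E(\cD)=\cD\cap\cM=\cQ .
\]
This proves (1). In (2), the Fourier coefficients $E(x\lambda_\gamma^*)$ of any $x\in\cD$ lie in $\cQ$. The partial Fourier sums of $x$, and their adjoints, converge to $x$ and $x^*$ in the norm defined by $(\varphi_1\otimes\varphi_2)\circ E$. By Lemma~\ref{lem:graph}, $x\in\cQ\rtimes\Gamma$. So $\cD=\cQ\rtimes\Gamma$.

Now consider the semisimple case. Density of the projections makes each $G_i$ ergodic on $G/\Gamma$. It is then weakly mixing, as it has no non-trivial finite dimensional unitary representation. The group $\Gamma\cap G_i$ is discrete and normal in $G_i$, hence trivial. So $\gamma\neq e$ implies that $\gamma_1\ne e$ and $\gamma_2\neq e$. By the Borel density theorem, the centralizer of a non-central element does not have finite covolume.
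\end{proof}

\section{Obstructions to splitting}\label{sec:obstruction}

\begin{proof}[Proof of Theorem~\ref{thm:obstruction}]
By uniqueness, we may use the datum constructed in Section~\ref{sec:main}.

(1) The formula for $\cQ\cap\cM_i$ is immediate from the definition. An invariant tensor product comes from a datum with trivial quantum group, so the second assertion follows from uniqueness.

(2) We treat $\cM_1$, the other case being symmetric. If $\pi\ne\mathbf 1$ and $a\in\cA_\pi$, then $\varphi_1(\sigma_g(a_j))=0$ for every $g\in G_1$. For a boundary the Poisson transform is injective, so $a=0$. Hence $I=\{\mathbf 1\}$.

If $\cM_1$ is abelian, expand $\alpha(a_ja'_l)=\alpha(a'_la_j)$ and cancel. This shows that $C$ is commutative, so $\K$ is a compact group.

If $\varphi_1$ is a trace and $a$ is as in \eqref{eq:normalized}, then also $\varphi_1(a_ja_l^*)=\delta_{jl}$. Applying \eqref{eq:invariant} to $a_ja_l^*$ gives $(\bar u^\pi)^*\bar u^\pi=1$. The matrix $\bar u^\pi$ is invertible, so it is unitary.

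(3) We use the free product actions of \cite{Ue99}. Let $(\cM_1,\varphi_1)$ be the free product of copies of $(L^\infty(\K),h)$ indexed by $\mathbb Z$, with embeddings $\iota_n$. The shift preserves $\varphi_1$ and is ergodic. If $h(a)=0$, then $(h\otimes\id)\Delta(a)=0$. It follows that the algebras $(\iota_n\otimes\id)\Delta(L^\infty(\K))$ are free with respect to $\varphi_1\otimes h$. So $\iota_n(a)\mapsto(\iota_n\otimes\id)\Delta(a)$ defines a right action on $\cM_1$. It commutes with the shift, and every irreducible representation occurs in it. The left action on a second copy $\cM_2$ is constructed in the same way.
\end{proof}

\begin{example}\label{ex:sharp}
Ergodicity of the $G_i$ on $\cN$ does not suffice in Theorem~\ref{thm:ift}. Let $G_i=\mathbb R/\mathbb Z$ act on $\cM_i=L^\infty(\mathbb R/\mathbb Z)$ by translation, and let $G$ act on $\cN=L^\infty(\mathbb R/\mathbb Z)$ through $x\mapsto x+g_1+g_2$. The projection
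\[
q(x,y_1,y_2)=1_{[0,1/2)}(x-y_1-y_2)
\]
is invariant. The invariant algebra generated by $\cN$ and $q$ has two dimensional fibers which vary with $x$, so it is not of the form $\cN\ot\cQ$. The obstruction here is an invariant ideal, as in \cite[Section~4]{AJZ25}.
\end{example}

\begin{example}
The stationary states cannot be omitted from Theorem~\ref{thm:lattice}. Take $\cM_i=L^\infty(G_i)$ with the left translation action, which is ergodic. Then $L^\infty(\Gamma\backslash G)\subset\cM$ is $\Gamma$-invariant, but it is not $G$-invariant unless $\Gamma$ is normal.
\end{example}

\section{On subfactors and group von Neumann algebras}\label{sec:inner}

\begin{proof}[Proof of Corollary~\ref{cor:subfactor}]
Let $G_i$ be a countable group of unitaries generating $\cN_i$. Its conjugation action on $\cM_i$ preserves the trace, and is ergodic because $\cN_i'\cap\cM_i=\C1$. Every intermediate algebra is $G$-invariant, so Theorems~\ref{thm:factor} and~\ref{thm:obstruction} give the description.

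Conversely, an action of $\K$ on $\cP_i$ which fixes $\cN_i$ pointwise commutes with $G_i$. So the data in the statement are Goursat data, which gives uniqueness, and their cotensor products contain $\cN_1\ot\cN_2$.
\end{proof}

\begin{remark}
The actions in Corollary~\ref{cor:subfactor} are minimal, so each $\cP_i^\K\subset\cP_i$ has depth at most two and index $\dim\cO(\K)$, see \cite{ILP98}. For example, suppose that $\cN_1\subset\cM_1$ is a maximal subfactor whose index is finite and not an integer. Then all intermediate algebras split, whatever the irreducible inclusion $\cN_2\subset\cM_2$ may be.
\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:isr}]
Let $G_1,G_2$ be the two groups. They act on $\cM_i=L(G_i)$ by conjugation, ergodically and preserving the canonical trace $\tau$. Let $\cQ=\cP_1\cotens_\K\cP_2$ be an invariant subalgebra. By the ISR property, $\cP_1=L(\Lambda)$ and $\cP_1^\K=L(\Sigma)$ for normal subgroups $\Sigma\le\Lambda$ of $G_1$. Consider the coaction
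\[
\delta:L(\Lambda)\to L(\Lambda)\ot L(\Lambda/\Sigma),\qquad\delta(\lambda_s)=\lambda_s\otimes\lambda_{s\Sigma}.
\]

Let $a,a'\in\cA_\pi$, with $a$ as in \eqref{eq:normalized}. Since $u^\pi$ is unitary, $\sum_ia'_i\sigma_g(a_i^*)$ is $\K$-invariant. So it lies in $L(\Sigma)$, and
\[
\sum_i\delta(a'_i)\,\delta(\sigma_g(a_i^*))=\sum_ia'_i\sigma_g(a_i^*)\otimes1 .
\]
Multiply on the right by $\delta(\sigma_g(a_j))=(\sigma_g\otimes\sigma_g)\delta(a_j)$, and average over $G_1$. As $G_1$ is ICC, the fixed points of the diagonal action lie in $1\otimes L(\Lambda/\Sigma)$. We obtain $\delta(a'_j)=\sum_ia'_i\otimes v^\pi_{ij}$, where $v^\pi_{ij}$ does not depend on $a'$.

Thus $\delta=(\id\otimes\kappa)\alpha$ on $\cP_1^0$, where $\kappa(u^\pi_{ij})=v^\pi_{ij}$. By cancellation, $\kappa$ is a unital $*$-homomorphism respecting the comultiplications. Both $(\id\otimes\tau)\delta$ and $(\id\otimes h)\alpha$ equal the trace preserving expectation onto $L(\Sigma)$. Hence $\tau\circ\kappa=h$, and $\kappa$ is injective.

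It follows that $C$ is cocommutative. So every $d_\pi$ equals $1$, and $\kappa(u^\pi)=\lambda_{s_\pi\Sigma}$ for distinct cosets $s_\pi\Sigma$. Since $\cP_1^0$ is weakly dense in $L(\Lambda)$, the space $\cA_\pi$ is weakly dense in $\lambda_{s_\pi}L(\Sigma)$. The symmetric argument applies to $\cB_\pi$. By Lemma~\ref{lem:algebraic} and the density of $\cQ_0$, the algebra $\cQ$ is the weakly closed span of the group unitaries that it contains. These form a normal subgroup of $G_1\times G_2$.
\end{proof}

\end{document}
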